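# The scaling limit of critical cluster volumes in hierarchical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study critical long-range percolation on the hierarchical lattice $\mathbb H^d_L$ below its upper-critical dimension, that is, for $d/3<\alpha<d$. Hutchcroft estimated the cluster volumes of this model up to constants and conjectured that the rescaled cluster sizes in a block converge to a non-zero fixed point of a renormalization map. We prove this conjecture for every $\alpha\in(d/3,d)$ on all but finitely many hierarchical lattices. His estimates then become asymptotic formulae. In particular,
$$\mathbb P_{\beta_c}(|K|\ge k)\sim\psi(k)\,k^{-(d-\alpha)/(d+\alpha)},$$
where $\psi$ is continuous, positive and log-periodic. We also show that $\psi$ cannot in general be replaced by a constant.

## 1 Introduction

The renormalization group explains critical phenomena through the convergence of a rescaled system to a fixed point. Below the upper-critical dimension this fixed point is not explicit, and convergence is hard to prove even for hierarchical models. For hierarchical spin systems, non-Gaussian fixed points were constructed by Bleher and Sinai [BS] near the critical dimension, and by Koch and Wittwer [KW] in dimension three with computer assistance.

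For hierarchical percolation, Hutchcroft [H1, H2] determined the critical two-point function and volume distribution up to constants. In low dimensions he proved that the rescaled cluster sizes are tight and conjectured that they converge [H2, Conjecture 7.1]. He also asked whether the renormalization map has any non-zero fixed point [H2, Problem 7.3]. His later series [H3] treats long-range percolation on $\mathbb Z^d$, giving scaling limits at and above the critical dimension and up-to-constants estimates below it. Chatterjee, Maniyar and Sen [CMS] obtained Erdős–Rényi scaling limits on the hierarchical lattice for non-summable kernels. To our knowledge, the low-dimensional conjecture was not known for any choice of parameters. Here we prove it for the whole low-dimensional range of $\alpha$, provided that $L^d$ exceeds an absolute constant.

### 1.1 The model

Let $\mathbb H^d_L=\bigoplus_{i\ge1}(\mathbb Z/L\mathbb Z)^d$, and let $\Lambda_n$ be the subgroup supported on the first $n$ coordinates. The cosets of $\Lambda_n$ are called $n$-blocks. Independently for each $n\ge1$ and each pair of points in a common $n$-block, place an edge of *level* $n$ with probability $1-\exp(-\beta L^{-(d+\alpha)n})$. This is the model of [H2].

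We always take $d/3<\alpha<d$ and $\beta=\beta_c$. Let $K$ be the cluster of the origin. Using only edges of level at most $n$, let $K_n$ be the cluster of the origin and let $K_{n,1},K_{n,2},\dots$ be the clusters in $\Lambda_n$ in decreasing order of size. With $\delta=(d+\alpha)/(d-\alpha)$, [H2, Theorem 1.2] states that
$$\mathbb E|K_n|^p\asymp L^{(\alpha+\frac{d+\alpha}2(p-1))n},\qquad \mathbb P(|K|\ge k)\asymp k^{-1/\delta},\tag{1.1}$$
with constants depending on $d,L,\alpha,p$. By [H2, Corollary 1.15], the sequences
$$\sqrt{\beta_c}\,L^{-\frac{d+\alpha}2n}\bigl(|K_{n,1}|,|K_{n,2}|,\dots\bigr)\tag{1.2}$$
are tight in $\ell^p_\downarrow\setminus\{0\}$ for every $p>2d/(d+\alpha)$.

For $X=(x_i)\in\ell^2_\downarrow$, the multiplicative coalescent $\mathrm{MC}_t(X)$ is the sequence of component masses obtained by joining each pair $i\neq j$ independently with probability $1-e^{-tx_ix_j}$. The renormalization map $\mathscr R$ sends the law of $X$ to that of
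$$L^{-\frac{d+\alpha}2}\,\mathrm{MC}_{L^{-d-\alpha}}\bigl(X^1\sqcup\dots\sqcup X^{L^d}\bigr),$$
where the $X^j$ are independent copies of $X$. The laws of (1.2) form an orbit of $\mathscr R$. The map is continuous by the Feller property of the coalescent [A, Proposition 5].

### 1.2 Results

**Theorem 1.1.** *There is an absolute constant $N_0$ with the following property. If $L^d\ge N_0$ and $d/3<\alpha<d$, then the law of (1.2) converges weakly on $\ell^2_\downarrow$ to a non-zero fixed point of $\mathscr R$.*

By tightness, the convergence also holds in $\ell^p_\downarrow$ for every $p>2d/(d+\alpha)$. The next theorem sharpens (1.1).

**Theorem 1.2.** *Under the same hypotheses, there are positive constants $A_p$ and a continuous positive function $\psi$ with $\psi(L^{(d+\alpha)/2}x)=\psi(x)$ such that, for each integer $p\geq 1$,*
$$\mathbb E|K_n|^p\sim A_pL^{(\alpha+\frac{d+\alpha}2(p-1))n}\qquad\text{and}\qquad\mathbb P(|K|\ge k)\sim\psi(k)k^{-1/\delta}.$$
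*For each fixed value of $\alpha/d$, the function $\psi$ is non-constant when $L^d$ is sufficiently large.*

**Remark 1.3.** The constant $N_0$ does not depend on $\alpha$, so only finitely many pairs $(d,L)$ are excluded. We do not prove the conjecture for those pairs. Our proof uses compactness and gives no numerical value for $N_0$.

### 1.3 Organization and proof overview

We show that the differences between consecutive laws in the orbit are summable. Replacing the $L^d$ children of a block one at a time, as in Lindeberg's method, gives a linear equation for these differences.

1. Sections 2 and 3 collect estimates on a single renormalization step.
2. Section 4 measures the smoothness of a function of the cluster sizes by how it changes when clusters merge. In these seminorms, the linear equation is controlled by connection probabilities between at most five clusters.
3. Section 5 treats large $L^{d-\alpha}$, where the equation is approximately two-dimensional. Criticality removes the expanding direction. In the other direction the differences either contract or eventually keep one sign, and both alternatives give summability.
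4. Section 6 treats bounded $L^{d-\alpha}$, where the equation is approximately one-dimensional and the sign argument applies again.
5. Section 7 deduces Theorem 1.2.

## 2 The coalescent and the critical orbit

### 2.1 Bernoulli lists

A *list* is a finite collection of positive masses, viewed as an element of $\ell^2_\downarrow$. We write $x_{\max}$ for the largest entry of $X$ and put $\sigma_p(X)=\sum x_i^p$. Give the entries independent exponential clocks $\xi_i$ of rates $x_i$, and set
$$F_X(h)=\sum_i x_i\mathbf 1(\xi_i\le h),\qquad H_h(X)=\sum_i x_i\min(1,hx_i).$$
Then $\frac12H_h(X)\le \mathbb E[F_X(h)\mid X]\le H_h(X)$ and $\|X\|_2\le1+H_1(X)$.

We use Limic's form [Li, Section 2] of Aldous's breadth-first walk. The lengths of the excursions of $F_X(h)-h/t$ above its running infimum are distributed as $t\,\mathrm{MC}_t(X)$. Each component consists of the entries whose clocks ring during one excursion.

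A random list is *Bernoulli* if it lists the cluster masses of independent bond percolation on a finite graph with deterministic vertex masses. This class is closed under scaling, independent unions and $\mathrm{MC}_t$. The universal tightness theorem [H2, Theorem 3.2] gives a universal $C$ such that, for all $p,u\ge1$,
$$\mathbb P\bigl(\|X\|_p\ge u\,\mathbb E\|X\|_p\bigr)\le Ce^{-u/C},\qquad \mathbb P\bigl(\|X\|_p<u^{-1}\mathbb E\|X\|_p\bigr)\le C/u.\tag{2.1}$$
It is stated there for unit masses, and extends by approximating each vertex by a tightly connected clump of small equal masses. In particular $\mathbb E\sigma_4\lesssim(\mathbb E\sigma_3)^{4/3}$. Also, tightness of $\|X\|_2$ over a family of Bernoulli lists implies a uniform exponential moment. We use this to pass from convergence in law to convergence of moments.

If $g_1,\dots,g_k\ge0$ and $g_j(x)/x$ is non-decreasing for $j\ge2$, then
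$$\mathbb E\sum_{i_1,\dots,i_k\text{ distinct}}\ \prod_jg_j(x_{i_j})\le\prod_j\mathbb E\sum_ig_j(x_i).\tag{2.2}$$
To see this, write the left side as a sum over $k$ vertices and reveal their clusters in turn. Each later cluster is explored in a subgraph, so is dominated by an unconditioned cluster.

The next lemma is a version of the mean-field inequalities of [AN, AB] and [H2, Section 4].

**Lemma 2.1.** *Let $X$ be Bernoulli, $X_t=\mathrm{MC}_t(X)$ and $y_p=\mathbb E\sigma_p(X)$.*

*(i) If $\varepsilon=1-ty_2>0$, then $\mathbb E\sigma_3(X_t)\le y_3\varepsilon^{-3}$ and $0\le y_2/\varepsilon-\mathbb E\sigma_2(X_t)\lesssim ty_3^{4/3}\varepsilon^{-3}$.*

*(ii) If $\mathbb EF_X(h)\le A+Bh$ for all $h$ and $tB<1$, then $\mathbb EF_{X_t}(h)\le(A+Bh)/(1-tB)$.*

*Proof.* (i) Let $y=\mathbb E\sigma_2(X_t)$. By Jensen's inequality and (2.2), $y'=\mathbb E\sum_{i\ne j}x_i^2x_j^2$ lies between $y^2-\mathbb E\sigma_4$ and $y^2$. Similarly $(\mathbb E\sigma_3)'\le3y\,\mathbb E\sigma_3$. This gives $y\le y_2/\varepsilon$ and the bound on $\sigma_3$. Now integrate
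$$\bigl(\varepsilon^2(y_2/\varepsilon-y)\bigr)'\le\varepsilon^2\,\mathbb E\sigma_4\lesssim y_3^{4/3}\varepsilon^{-2}.$$

(ii) By (2.2), $m(t,h)=\mathbb EF_{X_t}(h)$ satisfies
$$\partial_tm=\mathbb E\sum_{i\ne j}x_i^2e^{-hx_i}x_j(1-e^{-hx_j})\le m\,\partial_hm.$$
So $m$ is non-increasing along solutions of $dh/dt=-m$. Follow the solution through $(t,h)$ back to $(0,h_0)$ and put $m_0=m(0,h_0)$. Then $m(t,h)\le m_0\le A+B(h+tm_0)$. ∎

**Lemma 2.2.** *For each $C_0$ there are $\theta_0,C>0$ such that every Bernoulli list with $\mathbb EH_1\le2C_0$ satisfies*
$$\mathbb Ee^{\theta H_h(X)}+\mathbb Ee^{\theta F_X(h)}\le Ce^{2\theta\mathbb EH_h(X)}\qquad(h\ge0,\ 0\le\theta\le\theta_0).$$

*Proof.* Each expectation has the form $\mathbb E\prod(1+g(x_i))$, where $g(x)/x$ is non-decreasing and
$$g(x)\le2\theta x\min(1,hx)+e^{\theta x}\mathbf 1(\theta x>1).$$
By (2.2), it is at most $\exp\mathbb E\sum g(x_i)$. The second term contributes at most $\theta^2\mathbb E[\sigma_2e^{\theta\|X\|_2}]$ to the exponent, and this is bounded by (2.1). ∎

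### 2.2 The two regimes

Set
$$N=L^d,\qquad\rho=L^{-(d+\alpha)/2},\qquad\eta=\frac1{N\rho}=L^{-(d-\alpha)/2},\qquad\lambda^3=N\eta^3=L^{(3\alpha-d)/2}.$$
Thus $\eta<1<\lambda$ and $\rho=\eta^2\lambda^{-3}$. Let $X_n$ be $L^{-\alpha/2}$ times the list (1.2). Then $X_{n+1}$ has the law of $\rho\,\mathrm{MC}_{1/N}$ applied to $N$ independent copies of $X_n$. Put
$$s_n=\mathbb E\sigma_2(X_n),\qquad\gamma_n=\mathbb E\sigma_3(X_n).$$
For fixed parameters, (1.1) gives $0<\inf s_n\le\sup s_n<\infty$. When $s_n<1$, Lemma 2.1(i) gives $s_{n+1}\le L^{-\alpha}s_n/(1-s_n)$. Since $s_n\not\to0$, it follows that
$$s_n\ge1-L^{-\alpha}\qquad\text{for all }n.\tag{2.3}$$

By passing to a subsequence of putative counterexamples, it suffices to prove Theorem 1.1 far enough along any sequence of parameters for which $N\to\infty$ and $\eta,\lambda$ converge in $[0,\infty]$. We fix such a sequence until the end of Section 6. We call it **sparse** if $\eta\to0$ and **dense** otherwise.

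**Asymptotic notation.** Until the end of Section 6, limits and $o(1)$ refer to this sequence, and estimates are asserted for large $N$. Implicit constants may depend on the sequence and on the order of a moment. Unless stated otherwise, estimates are uniform in $n$, in the lists and functions involved, and in the parameter $c$ introduced next.

Dividing all masses by $\sqrt c$ changes the coalescence time from $1/N$ to $c/N$. We take $c=1$ in the sparse regime. In the dense regime $c\ge1$ may be arbitrarily large. For $Z=(z_1\ge z_2\ge\cdots)$, define
$$q(x)=\min(1,cx),\qquad\chi(Z)=c\sum_{i\ge2}z_i^2,\qquad\chi_*(Z)=c\sum_{i\ge2}z_i^2q(z_i).$$

Fix a sufficiently large constant $C_0$. Call a Bernoulli list *tame* if $\mathbb EH_h\le C_0(1+h/c)$ for all $h$, and define
$$w(X)=1+\sup_{h\ge0}\bigl(H_h(X)-3C_0h/c\bigr).$$
Then $\|X\|_2+H_c(X)\lesssim w(X)$. Adding or merging entries increases $w$, by at most the total mass of the entries created. Bounding the supremum using $h\in c\mathbb N$, Lemma 2.2 gives
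$$\mathbb Ee^{\theta_0w(X)}\lesssim1\qquad\text{for tame }X.\tag{2.4}$$

We put $W=e^{\theta w}$. All powers of $W$ used below have exponents depending only on $C_0$, and we choose $\theta>0$ so small that each is at most $e^{\theta_0w/2}$. When a deterministic list $X$ is under discussion, $f\lesssim_*g$ means that $f\lesssim W(X)^\varepsilon g$ for every fixed $\varepsilon>0$. This notation absorbs polynomials in $w(X)$.

### 2.3 A summability criterion

**Lemma 2.3.** *Let $C\ge1$ and let $\varepsilon$ be sufficiently small in terms of $C$. Suppose that $u_n\in\mathbb R$ and $v_n\ge0$ satisfy*
$$|u_{n+1}-\kappa_nu_n|\le\varepsilon v_n,\qquad v_{n+1}\le C|u_n|+\varepsilon v_n$$
*on an interval of integers starting at $n_0$.*

*(i) If $|\kappa_n|\le1-1/C$ throughout, then $|u_n|+\sqrt\varepsilon v_n$ decays geometrically.*

*(ii) If $\kappa_n\ge1/C$ throughout, then after an initial segment on which $\sum|u_n|\le2\sqrt\varepsilon v_{n_0}$, the $u_n$ are non-zero and have constant sign. If the interval is infinite and the partial sums of $u_n$ are bounded, then $\sum v_n<\infty$.*

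*Proof.* For (i), add $\sqrt\varepsilon$ times the second inequality to the first.

For (ii), we have $v_{n+1}\le v_n/2$ as long as $|u_n|\le\sqrt\varepsilon v_n$. This is the initial segment, which may be the whole interval. If $|u_n|>\sqrt\varepsilon v_n$, then $u_{n+1}$ has the same sign as $u_n$, with $|u_{n+1}|\ge|u_n|/(2C)$ and $v_{n+1}\le2C|u_n|$. So the inequality $|u_n|>\sqrt\varepsilon v_n$ persists, and both claims follow. ∎

## 3 A single renormalization step

Let $X^1,X^2,\dots$ be either $N$ or $N-1$ independent tame lists, which we call the *children*. For a deterministic list $Y$, define
$$Z=\rho\,\mathrm{MC}_{c/N}\Bigl(\bigsqcup_jX^j\Bigr),\qquad Y\bowtie Z=\rho\,\mathrm{MC}_{c/N}\Bigl(Y\sqcup\bigsqcup_jX^j\Bigr),$$
coupled by using the same edges. Given $Z$, an entry $y$ of $Y$ carries mass $\rho y$ and is joined to each entry $z$ of $Z$ with probability $1-e^{-c\eta yz}$. Define the concave function
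$$\varphi(t)=\eta^{-2}\Bigl(\frac1N\sum_j\mathbb EF_{X^j}(c\eta t)-\eta t\Bigr).$$
We say the children are *supercritical* if $\lambda\to\infty$, $\varphi$ has a zero $\zeta\asymp1$, and $\varphi(t)\gtrsim q(t)$ on $[0,\zeta/2]$. We read off the giant component from the walk, as suggested in [Li] (see also [CLL]).

**Proposition 3.1.** *Suppose the children are supercritical and fix a small $\varepsilon>0$. Then $|\varphi'(\zeta)|\asymp1$. For each list $Y$ there is an event $\mathcal G$, with $\mathbb P(\mathcal G^c)\lesssim(w(Y)^3/\lambda)^p$ for every $p$, such that $Y\bowtie Z=(z_i)$ satisfies $|z_1-\zeta|\le2\varepsilon$ on $\mathcal G$ and*
$$\|\chi\mathbf 1_{\mathcal G}\|_{L^p}\lesssim\lambda^{-3},\qquad\mathbb E[\chi_*;\mathcal G]\lesssim\lambda^{-6}.$$
*These constants may depend on $\varepsilon$. If $w(Y)$ is bounded, then*
$$\lambda^3\mathbb E[\chi;\mathcal G]=\frac{1+\eta\varphi'(\zeta)}{|\varphi'(\zeta)|}+O(\varepsilon)+o(1).$$

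*Proof.* Give clocks to the entries of $Y$ and of the children, and let $F$ be the associated process. The entries of $Y\bowtie Z$ are the excursion lengths of
$$\mathcal W(t)=\bigl(F(c\eta t)-N\eta t\bigr)/(N\eta^2).$$
For $k=2,3$ put $Q_k(t)=c^{k-1}N^{-1}\sum x_i^k\mathbf 1(\xi_i>c\eta t)$. When $Y$ is empty, $\mathcal W,Q_2,Q_3$ have means $\varphi$, $1+\eta\varphi'$ and $-\varphi''$.

*Fluctuations of $Q_k$.* For any deterministic list $V$ and $k=2,3$,
$$\Bigl\|c^{k-1}\sum_{x\in V}x^k\mathbf 1(\xi_x>h)\Bigr\|_{L^p}\lesssim(1+c/h)^3w(V).\tag{3.1}$$
Indeed, the summands are independent, and their $j$th moments add up to $O((1+c/h)^{3j}H_c(V))$. When $c=1$ the sum is also $O(w(V)^3)$ deterministically. Thus, in either regime and for $t\asymp1$, each child's contribution to $NQ_k(t)$ has bounded moments. It follows that $Q_k(t)$ is within
$$O\bigl(N^{-1/2}+w(Y)^3/N\bigr)=O\bigl(\eta w(Y)^3/\lambda\bigr)$$
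of the stated mean in $L^p$.

We also obtain $|\varphi''|\lesssim1$ near $\zeta$, and everywhere in the sparse regime. Together with $\varphi'\ge-1/\eta$, this gives $|\varphi'(\zeta)|\lesssim1$. Concavity gives $|\varphi(t)|\gtrsim|t-\zeta|$ for $t\ge\zeta/2$, so $|\varphi'(\zeta)|\asymp1$.

*Fluctuations of $\mathcal W$.* Independent non-negative increasing processes $F_j$ satisfy
$$\Bigl\|\sup_{h'\le h}\Bigl|\sum_j(F_j-\mathbb EF_j)(h')\Bigr|\Bigr\|_{L^{2p}}\lesssim\Bigl\|\sum_jF_j(h)^2\Bigr\|_{L^p}^{1/2}.$$
This follows from symmetrization and Dudley's bound [VW, Sections 2.2–2.3], since a coordinatewise increasing curve of Euclidean diameter $1$ has at most $1+r^{-2}$ points that are $r$-separated.

The $k$th moments of the summands of $F_X(h)$ add up to at most $\|X\|_2^{k-1}H_h(X)$. So (2.4) gives $\mathbb EF_{X^j}(c\eta t)^k\lesssim\eta q(t)$ for $t\le2\zeta$. By Rosenthal's inequality, when $Y$ is empty,
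$$\Bigl\|\sup_{[0,t]}|\mathcal W-\varphi|\Bigr\|_{L^p}\lesssim\bigl(q(t)/\lambda^3\bigr)^{1/2}\qquad\text{if }t\le2\zeta,\ q(t)\ge\lambda^{-3}.\tag{3.2}$$
Including $Y$ raises the walk on $[0,2\zeta]$, by $O(w(Y)\lambda^{-3})$ in $L^p$. Let $U=\sup\{t\le\zeta-\varepsilon:\mathcal W(t)\le0\}$. Applying (3.2) on dyadic ranges of $q(t)$ gives $\mathbb P(q(U)\ge r)\lesssim(\lambda^3r)^{-p}$ for every $p$. Hence $\|q(U)\|_{L^p}\lesssim\lambda^{-3}$.

*The event $\mathcal G$.* Let $t_*$ be the first time after $\zeta-\varepsilon$ at which $\mathcal W$ equals its running infimum. For a large constant $C$ independent of $\varepsilon$, let $\mathcal G_0$ be the event that
$$q(U)<\varepsilon,\qquad t_*\le\zeta+\varepsilon,\qquad|Q_2(t_*)-1-\eta\varphi'(\zeta)|\le C\varepsilon\eta,\qquad Q_3(t_*)\le C.$$
The preceding estimates and the monotonicity of $Q_k$ give $\mathbb P(\mathcal G_0^c)\lesssim(w(Y)^3/\lambda)^p$.

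On $\mathcal G_0$, the excursion ending at $t_*$ has length within $2\varepsilon$ of $\zeta$. Earlier excursions contribute at most $cU^2\le q(U)^2$ to $\chi$ and $\chi_*$. Given the history up to $t_*$, the later excursions form a coalescent on the unexplored entries. By Lemma 2.1(i), their lengths $z$ satisfy, conditionally on this history,
$$\mathbb E\sum cz^2=\frac{Q_2(t_*)}{N\eta^2(1-Q_2(t_*))}+O(\lambda^{-5}),\qquad\mathbb E\sum c^2z^3\lesssim\lambda^{-6}.$$
By (2.1), $\sum cz^2$ has $L^p$ norm $O(\lambda^{-3})$. All the claims follow with $\mathcal G=\mathcal G_0\cap\{\sum cz^2<\zeta^2/4\}$. ∎

We call $Z$ **regular** in either of the following situations.

- In the sparse regime: $\mathbb E\sigma_2(Z)\le C_0-1$, and either $\lambda$ is bounded or the children are supercritical.
- In the dense regime: the children are supercritical, and each satisfies $\mathbb Ex_{\max}\le2$, $\mathbb Ex_{\max}^{-1}\le3$ and $\mathbb E\chi\le1/4$.

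**Lemma 3.2.** *If $Z$ is regular, then for every list $X$, the list $X'=X\bowtie Z=(z_i)$ satisfies*
$$\mathbb Ee^{\theta_0w(X')/2}\lesssim_*1,\qquad\|\chi(X')\|_{L^p}\lesssim_*\lambda^{-3}.$$
*In the dense regime, also $\|1/z_1\|_{L^p}\lesssim1$. If the children are supercritical and $w(X)$ is bounded, then $z_1-\zeta\to0$ in every $L^p$ and*
$$\lambda^3\mathbb E\chi(X')=\frac{1+\eta\varphi'(\zeta)}{|\varphi'(\zeta)|}+o(1),\qquad\mathbb E\chi_*(X')\lesssim\lambda^{-6}.\tag{3.3}$$

*Proof.* Take $h=cw(X)$ in the definition of $w$. The entries of $X$ exceeding $1/h$ have total mass $m\le4C_0w(X)$. The others form a list $Y$ with $\sigma_2(Y)\le4C_0/c$. In the natural coupling,
$$w(X')\le w(Y\bowtie Z)+\rho m+F_{Y\bowtie Z}(c\eta m).\tag{3.4}$$

In the sparse regime, put $s=\mathbb E\sigma_2(Z)$. Decomposing a path at its visits to $Y$ and using the BK inequality gives
$$\mathbb E\sigma_2(Y\bowtie Z)\le s+\frac{(\rho+\eta s)^2\sigma_2(Y)}{1-(N^{-1}+\eta^2s)\sigma_2(Y)}\le C_0.$$
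In the dense regime, each child has $\mathbb EF(h)\le2+h/(4c)$, so Lemma 2.1(ii) gives
$$\mathbb EF_{Y\bowtie Z}(h)\le4/\eta+h/(cN\eta^2).$$
In both cases $Y\bowtie Z$ is tame and $\mathbb EH_{c\eta m}(Y\bowtie Z)\le C_0+o(1)w(X)$. The first claim follows from (3.4), (2.4), Lemma 2.2 and Cauchy–Schwarz.

In the sparse regime this gives $\|\chi(X')\|_{L^p}\lesssim_*1$, which suffices when $\lambda$ is bounded. To obtain the same bound in the dense regime, let $x_*$ be the largest entry among all the children. By independence, $\mathbb Ex_*^{-p}\le3^p$ for each fixed integer $p$. Run the coalescent without $x_*$, obtaining a list $V$ with $w(V)\le w(X')$, and then insert $x_*$. We have $\chi(X')\le c\sum z^2$, summed over the entries of $V$ not joined to $x_*$. Now apply (3.1) with $h=c\eta x_*$.

With these bounds, $\mathcal G^c$ contributes negligibly in Proposition 3.1. This proves the claims about $\chi$, $\chi_*$ and $z_1-\zeta$. Finally, in the dense regime $z_1\ge\rho x_*$ and $\mathbb P(z_1<\zeta/2)\lesssim N^{-p}$ for every $p$, by comparison with empty $X$. These give the negative moments. ∎

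## 4 Linearizing the renormalization map

### 4.1 Test functions

A *test function* is a function $\Phi$ on $\ell^1_\downarrow$ that is $\ell^2$-continuous on each $\ell^1$-ball. These balls are compact in $\ell^2_\downarrow$.

Mark $k$ entries $x_1,\dots,x_k$ of a list $X$, in any order, and let $\pi$ be a partition of $[k]=\{1,\dots,k\}$. For $J\subseteq[k]$, let $X^{\pi|J}$ be the list obtained by merging the marked entries according to the restriction of $\pi$ to $J$. Define
$$\Delta_\pi\Phi(X)=\sum_{J\subseteq[k]}(-1)^{k-|J|}\Phi(X^{\pi|J}),\qquad\text{so that}\qquad\Phi(X^\pi)=\sum_{J\subseteq[k]}\Delta_{\pi|J}\Phi(X).\tag{4.1}$$
We call $\Delta_\pi\Phi$ a difference of order $k$. It vanishes if $\pi$ has a singleton. Write $D_{xy}$ for the change caused by merging $x$ and $y$, and $\Delta_{xyy'}$ for the one-block difference of order three. Then
$$D_{xy}D_{xy'}=\Delta_{xyy'}+D_{yy'}.\tag{4.2}$$

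Let $[\Phi]_k$ and $[\Phi]_*$ be the least constants such that, for all lists and all distinct marked entries,
$$|\Delta_\pi\Phi|\le[\Phi]_k\frac Wc\prod_{i=1}^kq(x_i),$$
$$|D_{xy}D_{x'y'}\Phi|\le[\Phi]_*\frac{Wq(y)q(x')q(y')}{c(1+cx)},\qquad|D_{xy}D_{xy'}\Phi|\le[\Phi]_*\frac{Wq(y)q(y')}{c(1+cx)}.$$
Set $[\Phi]=\sum_{k=2}^5[\Phi]_k$ in the sparse regime, and add $[\Phi]_*$ to this sum in the dense regime.

We will often *peel* mass from an entry. This means splitting it off in small pieces and letting their size tend to zero, so that they can be discarded by continuity. For example, if $\tilde X\le X$ entrywise, peeling gives
$$|\Phi(X)-\Phi(\tilde X)|\le[\Phi]_2W(X)\sum_i(x_i-\tilde x_i)q(x_i).\tag{4.3}$$

Let $\mu_n$ be the law of $X_n/\sqrt c$ and put $\nu_n=\mu_{n+1}-\mu_n$. A *hybrid at scale $n$* is a list $Z$ built from $j$ children of law $\mu_{n+1}$ and $N-1-j$ children of law $\mu_n$. Put
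$$T\Phi(X)=N\,\mathbb E\Phi(X\bowtie Z),$$
and let $T_n$ be the average of these operators over $0\le j\le N-1$. They preserve test functions, by the Feller property. Replacing the children one at a time gives
$$\nu_{n+1}(\Phi)=\nu_n(T_n\Phi).\tag{4.4}$$

Sections 5 and 6 prove the following statement.

**Proposition 4.1.** *For large $N$ and a suitable $c$, we have $\sum_n|\nu_n(\Phi)|<\infty$ whenever $[\Phi]<\infty$.*

*Proof of Theorem 1.1 given Proposition 4.1.* Let $\Phi=\exp(-\sum g(x_i))$, where $g\ge0$ is smooth and compactly supported in $(0,\infty)$. Each $\Delta_\pi\Phi$ has bounded derivatives in the marked masses and vanishes when any of them is zero. So it is $O(\prod x_i)$, and $[\Phi]<\infty$ using (4.2). Hence $\mu_n(\Phi)$ converges. These Laplace functionals determine a law on $\ell^2_\downarrow$, so tightness in $\ell^2_\downarrow\setminus\{0\}$ gives convergence to a non-zero limit. By continuity of $\mathscr R$, the limiting law of (1.2) is a fixed point. ∎

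### 4.2 Differences of $T\Phi$

**Proposition 4.2.** *If $Z$ is regular and $\pi$ has order $2\le k\le5$, then*
$$|\Delta_\pi T\Phi(X)|\lesssim_*\eta^{k-3}\bigl([\Phi]_2+\lambda^{-3}[\Phi]\bigr)\,c^{-1}\prod_iq(x_i).$$
*In the dense regime, also $[T\Phi]_*\lesssim[\Phi]_2+[\Phi]/N$.*

We first set up notation. Let $Y$ consist of the unmarked entries of $X$, and write $Z^+=Y\bowtie Z=(z_j)$, $\chi=\chi(Z^+)$ and $\bar\chi=\chi+\lambda^{-3}$. Put $h_i=c\eta x_i$. The list $X'=X\bowtie Z$ is obtained from $Z^+$ by adding vertices $i\in[k]$ of masses $\rho x_i$. Vertex $i$ is joined to $z_j$ with probability $1-e^{-h_iz_j}$ and to vertex $i'$ with probability $1-e^{-h_i\rho x_{i'}}$. Let $A_i$ be the mass of the cluster of $i$.

The clusters of $X'$ partition $[k]$ into *groups*. A group is *small* if its cluster does not contain $z_1$. An index is *lone* if it forms a group by itself. A *pattern* specifies the groups and the set $I$ of indices joined directly to $z_1$.

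We write $M$ for any polynomial in $w(X)$, $w(Z^+)$, $\chi$ and, in the dense regime, $1/z_1$. By Lemma 3.2, $\|M\|_{L^p}\lesssim_*1$.

**Lemma 4.3.** *For a pattern with $\ell$ small groups, and $C$ depending only on $C_0$,*
$$\mathbb E\Bigl[M\,W(X')^C\prod_{i\text{ lone and small}}cA_i\ ;\ \text{pattern}\Bigr]\lesssim_*\eta^k\lambda^{-3\ell}\prod_iq(x_i).$$
*In the dense regime the right side may be divided by $1+cx_1$, unless $1\in I$ and all small groups are singletons.*

*Proof.* Condition on $Z^+$. The edges to $z_1$ contribute a factor $1-e^{-h_iz_1}\le\eta q(x_i)M$ for each $i\in I$, and a factor $e^{-h_iz_1}$ for each $i\notin I$.

If the pattern occurs, there is an open forest on $[k]$ and some of $z_2,z_3,\dots$ with the following properties. Its roots are the elements of $I$ and one element of each small group, and all its leaves lie in $[k]$. There are boundedly many shapes for this forest, and we sum over them.

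A branch directly below $j\in[k]$ has one of two forms. It may be a child $i\in[k]$, which has probability at most $h_i\rho x_j$. Or it may be an entry of $Z^+$ with children $i_1,\dots,i_m$, which has total probability at most
$$h_jh_{i_1}\cdots h_{i_m}\sum_{l\ge2}z_l^{m+1}.$$
In either case the branch costs $\eta x_j\bar\chi M$, times $h_i$ for each child $i$. For a lone small index $i$, expanding $A_i$ over the neighbours of $i$ gives the factor $c\rho x_i+h_i\chi\le h_i\bar\chi$.

Thus each small group contributes a factor $\bar\chi$. Each $i\notin I$ contributes $h_ie^{-h_iz_1}$, with an additional $1/c$ if it is the root of a small group that is not a singleton. All other factors are at most $M$. Now $h_ie^{-h_iz_1}\le\eta q(x_i)M$, and in the dense regime this bound may be divided by $1+cx_i$. Also $1/c\le M/(1+cx_1)$.

It remains to account for $W(X')$. We have conditioned at most $3k$ edges to be open and some others to be closed. The resulting configuration is dominated by the unconditioned one with $3k$ extra edges, and these edges increase $w$ by at most a constant factor. Lemma 3.2 and Hölder's inequality finish the proof. ∎

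*Proof of Proposition 4.2.* Merging entries of $X$ has the same effect in law as merging their clusters in $X'$. So $\Delta_\pi T\Phi(X)$ is $N$ times the expectation of an alternating sum, over $J\subseteq[k]$, of values of $\Phi$ at mergers of $X'$.

Expand each value by (4.1) into differences of $\Phi$ at $X'$. A difference not involving the cluster of a lone index $i$ appears equally for $J$ and $J\cup\{i\}$, and cancels. The terms of order zero also cancel. Hence the alternating sum vanishes if there is only one group. Otherwise it is at most a constant times
$$c^{-1}W(X')\prod_{i\text{ lone}}q(A_i)$$
multiplied by $[\Phi]_2$ if there are two groups, and by $[\Phi]$ if there are more. These cases have $\ell\ge1$ and $\ell\ge2$ respectively. Since $N\eta^k\lambda^{-3}=\eta^{k-3}$, Lemma 4.3 gives the first claim.

We turn to $[T\Phi]_*$. When $cx\le1$, the required bound follows from the first claim and (4.2). Suppose $cx>1$ and take $x_1=x$.

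On patterns where Lemma 4.3 supplies the factor $(1+cx)^{-1}$, argue as above. The only change concerns the term $D_{yy'}$ in (4.2) when $x$ is lone and small, since this term lacks the factor $q(A_1)$. It vanishes unless there are three groups. In that case $\ell\ge2$, and we may insert the factor $NcA_1\ge1$.

On the other patterns, $x$ is joined to $z_1$ and all small groups are singletons. The alternating sum vanishes unless $y$ is small and $\ell\ge2$. It is then one of the two differences defining $[\Phi]_*$, with $A_1\ge z_1$ in the role of $x$. Since $(1+cz_1)^{-1}\le M/(1+cx)$, Lemma 4.3 shows that these patterns contribute $O([\Phi]_*/N)$. ∎

## 5 The sparse regime

Here $c=1$ and $\eta\to0$. We first show that
$$1/2\le s_n\le2\qquad\text{for all }n.\tag{5.1}$$
The lower bound follows from (2.3). Suppose $s_n>2$. Divide the masses by $\sqrt{s_n}$ and reduce the resulting coalescence time $s_n/N$ to $2/N$. The walk representation bounds the largest cluster below by $F(h)-Nh/2$. By (2.1) this has mean at least $N(h/2-Ch^2)$. Hence $s_{n+1}\gtrsim\eta^{-2}s_n$, and iterating contradicts $\sup s_n<\infty$.

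In particular $X_n$ is tame and $\gamma_n\lesssim1$. Define
$$e_n=\nu_n(\sigma_2),\qquad u_n=\nu_n(\sigma_3)=\gamma_{n+1}-\gamma_n,\qquad v_n=\sup_{[\Phi]\le1}|\nu_n(\Phi)|.$$
By (4.3) and (2.4), $|e_n|+|u_n|\lesssim v_n\lesssim1$. We must show that $\sum v_n<\infty$.

### 5.1 Reduction to one dimension

We begin with a Taylor theorem for merging differences.

**Lemma 5.1.** *Suppose a test function $\Psi$ satisfies $|\Delta_\pi\Psi|\lesssim_*E\prod x_i$ for all differences of orders four and five. Then there are $a,b$ with $|a|\lesssim[\Psi]_2$ and $|b|\lesssim[\Psi]_3$ such that $[\Psi-a\sigma_2-b\sigma_3]\lesssim E$. On one-entry lists, $\Psi((x))=\Psi(\emptyset)+ax^2+bx^3+O(x^4)$ as $x\to0$.*

*Proof.* Let $g_k(x_1,\dots,x_k;Y)$ be the one-block difference of order $k$ with unmarked entries $Y$. We omit $Y$ when it is empty. Merging two entries of $Y$ changes $g_k$ by a difference of order $k+2$. Peeling therefore gives
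$$|g_k(x_1,\dots,x_k;Y)-g_k(x_1,\dots,x_k)|\lesssim_*E\sigma_2(Y)\prod x_i\qquad(k=2,3).\tag{5.2}$$
By (4.1),
$$g_3(x+x',y,z)=g_3(x,y,z;x')+g_3(x',y,z;x)+g_4(x,x',y,z)-D_{xx'}D_{yz}\Psi,$$
$$g_2(x+x',y)=g_2(x,y;x')+g_2(x',y;x)+g_3(x,x',y).$$

Suppose a continuous $g$ on $[0,R]$ satisfies $|g(x+x')-g(x)-g(x')|\le Axx'$. Then $g(x)/x$ oscillates by at most $AR$. For commensurable arguments this follows by subdividing into equal pieces, and in general by continuity.

Apply this in each variable. The function $g_3/(xyz)$ has oscillation $\lesssim_*ER$ on $(0,R]^3$, so it has a limit $6b$ at the origin. After subtracting $b\sigma_3$ from $\Psi$, the same argument shows that $g_2/(xy)$ has oscillation $\lesssim_*ER^2$ on $(0,R]^2$. Call its limit $2a$. Differences of orders four and five annihilate $\sigma_2$ and $\sigma_3$, so (5.2) gives the seminorm bound. Peeling a single entry gives the expansion. ∎

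For a random list $(z_i)$, write
$$S_{pp'}=\mathbb E\sum_{i\ne j}z_i^pz_j^{p'},\qquad S_{222}=\mathbb E\sum_{i,j,k\text{ distinct}}z_i^2z_j^2z_k^2,$$
$$\Sigma=S_{222}-\tfrac32(S_{42}+S_{33})+3S_{32}^2/S_{22}.$$

**Proposition 5.2.** *Suppose all hybrids at all scales are regular and have $\lambda^3S_{22}\gtrsim1$. Let $\kappa_n=\lambda^3\Sigma$, computed for a uniformly chosen hybrid at scale $n$. Then*
$$|u_{n+1}-\kappa_nu_n|\lesssim\eta v_n,\qquad v_{n+1}\lesssim|u_n|+\eta v_n.$$

*Proof.* By (4.4), Proposition 4.2 and Lemma 5.1,
$$\nu_{n+1}(\Phi)=a(\Phi)e_n+b(\Phi)u_n+O(\eta[\Phi]v_n),\tag{5.3}$$
where $|a(\Phi)|\lesssim[\Phi]/\eta$ and $|b(\Phi)|\lesssim[\Phi]$. To find $a_p=a(\sigma_p)$ and $b_p=b(\sigma_p)$, expand
$$N\,\mathbb E\Bigl[\Bigl(\rho x+\sum z_iB_i\Bigr)^p-\sum z_i^pB_i\Bigr]$$
in $x$, where the $B_i$ are conditionally independent indicators with means $1-e^{-\eta xz_i}$. Since $N\rho\eta=1$, the terms involving $\rho x$ contribute $O(1)$ to $a_p$ and $O(\eta)$ to $b_p$. Thus, with errors $O(\eta)$,
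$$\eta a_2=\lambda^3S_{22},\quad\eta a_3=3\lambda^3S_{32},\quad b_2=-\lambda^3S_{32},\quad b_3=\lambda^3\bigl(S_{222}-\tfrac32(S_{42}+S_{33})\bigr).$$
In particular $a_2\asymp1/\eta$ and $b_3-a_3b_2/a_2=\kappa_n+O(\eta)$.

We claim that $|e_n|\le C\eta v_n$ for all $n$, where $C$ is a large constant. If this fails at $n$, then (5.3) gives $|e_{n+1}|\gtrsim|e_n|/\eta$ and $v_{n+1}\lesssim|e_{n+1}|$. So it also fails at $n+1$, and $|e_n|$ grows geometrically, contradicting (5.1).

The claim and (5.3) give $v_{n+1}\lesssim v_n$, and hence $|e_{n+1}|\lesssim\eta v_n$. Taking $\Phi=\sigma_2$ in (5.3) now yields $a_2e_n=-b_2u_n+O(\eta v_n)$. Substituting this back into (5.3) proves both estimates. ∎

### 5.2 Above the critical window

*Proof of Proposition 4.1 when $\eta\to0$ and $\lambda\to\infty$.* We show by induction that $\gamma_n\ge1/2$ and $s_n-1\asymp\eta$. Note that $\gamma_0=s_0^{3/2}\ge1/2$ by (2.3).

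Suppose $\gamma_n\ge1/2$. For a fixed $b>0$, rescale $X_n$ so that $\mathbb E\sigma_2=1+b\eta$. The rescaled list has $\mathbb E\sigma_3=\gamma\asymp1$. Using $N$ copies of it as children gives
$$\varphi(t)=bt-\gamma t^2/2+O(\eta t^3).$$
These children are supercritical with $\zeta=2b/\gamma+o(1)$. Proposition 3.1 and (2.1) give $\mathbb E\sigma_p(Z)=\zeta^p+o(1)$.

Scaling up the children increases $\mathbb E\sigma_2(Z)$. Taking $b$ small and then large, (5.1) forces $s_n-1\asymp\eta$. The calculation therefore applies to $X_n$ itself:
$$s_{n+1}=\zeta^2+o(1),\qquad\gamma_{n+1}=\zeta^3+o(1),\qquad\zeta=\frac{2(s_n-1)}{\eta\gamma_n}+o(1).$$
By (2.3) we get $\gamma_{n+1}\ge1/2$, which completes the induction.

It follows that, uniformly in $n$, we have $\gamma_n\to1$, $s_n=1+(\frac12+o(1))\eta$, and
$$X_n\to(1,0,0,\dots)\quad\text{in probability in }\ell^2.\tag{5.4}$$
Every hybrid has $\varphi(t)=(t-t^2)/2+o(t)$ for bounded $t$, and so is regular. By Lemma 3.2, $z_1\to1$, $\lambda^3\mathbb E\chi\to2$ and $\|\chi\|_{L^p}\lesssim\lambda^{-3}$. Consequently
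$$\lambda^3(S_{22},S_{32},S_{42},S_{33},S_{222})\to(4,2,2,0,0).$$
Thus $\kappa_n\to0$ uniformly in $n$. Proposition 5.2 and Lemma 2.3(i) give $\sum v_n<\infty$. ∎

### 5.3 In and below the critical window

Now suppose $\lambda$ has a finite limit. Let $\Xi(t)$ be the standard multiplicative coalescent. Aldous's theorem [A, Proposition 4] states that $\mathrm{MC}_\tau(X)\to\Xi(t)$ in law in $\ell^2$ whenever
$$\sigma_3/\sigma_2^3\to1,\qquad\tau-1/\sigma_2\to t,\qquad x_{\max}/\sigma_2\to0.$$

Given children with bounded $\mathbb E\sigma_2$, set
$$s=\frac1N\sum_j\mathbb E\sigma_2(X^j),\qquad\gamma=\frac1N\sum_j\mathbb E\sigma_3(X^j),\qquad t=(s-1)N^{1/3}\gamma^{-2/3}.$$
By (2.1), the values of $\sigma_2$ and $\sigma_3$ on their union fluctuate by $O(\sqrt N)$, and its largest entry is $O(\log N)$ with high probability. Apply Aldous's theorem after multiplying the masses by $\gamma^{1/3}N^{-2/3}$. If $\gamma\asymp1$ and $t$ is bounded, we obtain
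$$Z\approx\lambda^{-1}\gamma^{-1/3}\,\Xi(t).\tag{5.5}$$
This means convergence in law and of moments along any subsequence on which $t$ and $\gamma$ converge.

Put $f_p(t)=\mathbb E\sigma_p(\Xi(t))$. The coalescent dynamics give $f_2'=S_{22}$, and $f_2$ increases from $0$ to $\infty$. Using the limiting value of $\lambda$, define $t(\gamma)$ and $\Gamma(\gamma)$ by
$$f_2(t(\gamma))=\lambda^2\gamma^{2/3},\qquad\Gamma(\gamma)=(f_3/f_2^{3/2})(t(\gamma)).$$

**Lemma 5.3.** *We have $|d\log\Gamma/d\log\gamma|<1$ everywhere. For the list $\lambda^{-1}\gamma^{-1/3}\Xi(t(\gamma))$, we have $\lambda^3\Sigma=\Gamma'(\gamma)$.*

*Proof.* We use three results of Janson and Spencer [JS, Theorem 4.1, Remark 4.4 and Theorem 8.1].

- The intensity of $\Xi(t)$ is $n_t(x)=n_0(x)e^{x^2t/2-xt^2/2}$. Hence $S_{22}=f_2'=f_4/2-tf_3$.
- We have $f_3=2+2tf_2$.
- Under the Palm measure at $x$, the other entries are distributed as $\Xi(t-x)$.

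Replace $t$ by $t-x$ in the two moment identities, and integrate against $x^2n_t(x)$ or $x^3n_t(x)$. This gives
$$S_{222}=\tfrac12S_{42}+S_{33}-tS_{32},\qquad3S_{32}=2f_2+2tS_{22},\qquad S_{33}+2S_{42}=2f_3+2tS_{32}.$$
Put $r=f_2S_{32}/(f_3S_{22})$. These identities show that $\Xi(t)$ has $\Sigma=(2r-1)f_3$ and $f_3'=3S_{32}$. The latter gives $d\log\Gamma/d\log\gamma=2r-1$.

Since $f_2(t-x)$ is strictly decreasing in $x$, Chebyshev's correlation inequality for the measure $x^2n_t(x)\,dx$ gives $0<r<1$. Finally, $\Sigma$ is homogeneous of degree six, so the rescaled list has
$$\lambda^3\Sigma=\frac{(2r-1)f_3}{\lambda^3\gamma^2}=(2r-1)\frac{\Gamma(\gamma)}\gamma=\Gamma'(\gamma).\qquad∎$$

*Proof of Proposition 4.1 when $\lambda$ is bounded.*

**Step 1: small $\gamma_n$.** Let $\gamma_+<1/4$ be a small constant. If $\gamma_n\le\gamma_+$, then
$$L^{-\alpha}/8\le1-s_n\le L^{-\alpha}.$$
The upper bound is (2.3). If the lower bound failed, we could reduce the coalescence time until $\varepsilon=L^{-\alpha}/8$ in Lemma 2.1(i). This would give $s_{n+1}\ge8s_n-C\lambda^4\gamma_n^{4/3}>2$, contradicting (5.1).

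Lemma 2.1(i) now gives $\gamma_{n+1}\lesssim\gamma_n$. If both $\gamma_n$ and $\gamma_{n+1}$ are at most $\gamma_+$, it also shows that each hybrid has $1/2\le\mathbb E\sigma_2\le8$ and $\mathbb E\sigma_3\lesssim\gamma_+$. By (2.1) and Jensen's inequality,
$$S_{22}\ge\tfrac14-O(\gamma_+^{4/3}),\qquad S_{222}\ge\tfrac18-O(\gamma_+^{4/3}),\qquad S_{42}+S_{33}=O(\gamma_+^{4/3}).$$
We fix $\gamma_+$ so that $S_{22}\geq 1/8$ and $\kappa_n\ge1/16$ in this situation.

**Step 2: $\gamma_n$ bounded below.** Let $t_n$ be the value of $t$ for $N$ copies of $X_n$. If $\gamma_n\gtrsim1$, then $t_n$ is bounded. To see this, rescale $X_n$ so that $t$ is a large positive or negative constant, and compare (5.5) with (5.1).

Together with Step 1, this gives $s_n=1+o(1)$ for all $n$. So (5.5) yields
$$t_n=t(\gamma_n)+o(1),\qquad\gamma_{n+1}=\Gamma(\gamma_n)+o(1)\qquad\text{when }\gamma_n\gtrsim1.\tag{5.6}$$
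By (5.6) and Step 1, there is a constant $\gamma_-\in(0,\gamma_+/2)$ such that
$$\max(\gamma_n,\gamma_{n+1})>\gamma_+\quad\Longrightarrow\quad\min(\gamma_n,\gamma_{n+1})\ge2\gamma_-.\tag{5.7}$$
Every hybrid is therefore covered either by Step 1 or by (5.5). For large enough $C_0$, all hybrids are regular and have $S_{22}\gtrsim1$. Thus Proposition 5.2 applies.

**Step 3: conclusion.** Suppose first that $\gamma_n\ge\gamma_-$ for all $n$. By Lemma 5.3, $\Gamma$ is a uniform contraction in the variable $\log\gamma$ on the relevant compact interval. So (5.6) gives $\limsup_n|\gamma_{n+1}-\gamma_n|=o(1)$. For large $n$, all hybrids then have parameters $(t(\gamma_n),\gamma_n)+o(1)$, and $\Gamma(\gamma_n)/\gamma_n=1+o(1)$. By Lemma 5.3, $|\kappa_n|$ is at most a constant smaller than $1$. Lemma 2.3(i) applies.

Otherwise, let $n_1$ be the first index with $\gamma_{n_1}<\gamma_-$. Consider the maximal interval containing $n_1$ on which $\gamma_n\le\gamma_+$. Since $\gamma_0>\gamma_+$, (5.7) shows that its first index $n_0$ has $\gamma_{n_0}\ge2\gamma_-$. Apply Lemma 2.3(ii) on this interval. The initial segment changes $\gamma_n$ by only $O(\sqrt\eta)$, whereas $\gamma_{n_1}-\gamma_{n_0}<-\gamma_-$. So the constant sign of $u_n$ is negative. The sequence $\gamma_n$ can then never rise above $\gamma_+$ again. The interval is infinite, and the lemma gives $\sum v_n<\infty$. ∎

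## 6 The dense regime

Here $\eta\asymp1$ and $\lambda^3\asymp N$. Let $\vartheta(c)$ be the largest solution of $\vartheta=1-e^{-c\vartheta}$.

### 6.1 Concentration of the critical orbit

**Lemma 6.1.** *Uniformly in $n$, we have $s_n-1\gtrsim1$, $\vartheta(s_n)=\eta+o(1)$ and $s_{n+1}/s_n\to1$. With $c=s_n$, the list $X_n/\sqrt{s_n}$ satisfies*
$$\mathbb E|x_{\max}-1|+\mathbb E\chi=o(1),\qquad\mathbb Ex_{\max}^{-1}\le2.$$

*Proof.* Fix $c_0\in(1,2)$ with $\vartheta(c_0)\le\eta/4$, and fix a small $\varepsilon>0$. Put $c=\max(s_n,c_0)$. Assume inductively that $X_n/\sqrt{s_n}$ satisfies the displayed bounds with $\varepsilon$ in place of $o(1)$. This holds for $n=0$, when the list is $(1)$.

Use $N$ copies of this list as children. For bounded $t$,
$$\eta^2\varphi(t)=1-e^{-c\eta t}-\eta t+O(\sqrt\varepsilon\,q(t)).$$
So $Z$ is regular, with $\zeta=\vartheta(c)/\eta+O(\sqrt\varepsilon)$. Lemma 3.2 gives $\mathbb E\sigma_2(Z)=\zeta^2+o(1)$. If $s_n<c_0$, monotonicity in the coalescence time gives $s_{n+1}\le c_0(\zeta^2+o(1))<1/2$, contradicting (2.3). Thus $c=s_n$ and $X_{n+1}$ has the law of $\sqrt{s_n}Z$.

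Lemma 3.2 now proves the displayed bounds at scale $n+1$, with error $o(1)$. This completes the induction. Repeating the calculation with these smaller errors gives
$$s_{n+1}/s_n=(\vartheta(s_n)/\eta)^2+o(1).$$
Since $\vartheta$ is increasing, a fixed discrepancy between $\vartheta(s_n)$ and $\eta$ would make $s_n$ grow or decay geometrically forever. Both are impossible. ∎

### 6.2 Approximation by a rank-one operator

Let $G(X)=\sum x_i(1-e^{-c\eta x_i})$. Its one-block differences of order at least two equal $\partial_h\prod_i(e^{-hx_i}-1)$ at $h=c\eta$. Its differences with several blocks vanish. Also $D_{xy}D_{xy'}G$ equals $\partial_h[e^{-hx}(e^{-hy}-1)(e^{-hy'}-1)]$ at the same point. Hence $[G]\lesssim1$. With $h_x=c\eta x$,
$$D_{xy}G=(1-e^{-h_x})\,ye^{-h_y}+(1-e^{-h_y})\,xe^{-h_x}.\tag{6.1}$$

**Lemma 6.2.** *If $[\Phi]<\infty$, then $A\mapsto\Phi((A))$ is differentiable. Its derivative $\partial\Phi$ at $A=1$ satisfies $|\partial\Phi|\lesssim[\Phi]_2$. For every list $X=(A,B)\sqcup V$,*
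$$|D_{AB}\Phi(X)-B\,\partial\Phi|\lesssim[\Phi]W(X)^C\,B\,\frac{|A-1|+B+q(B)+c\sigma_2(V)}{\min(A,1)}.$$

*Proof.* Put $g(A,V)=\Phi((A+B)\sqcup V)-\Phi((A)\sqcup V)$. By peeling, $g$ is a limit of sums of differences $D_{xy}\Phi$ with $x\ge A$ and $\sum y=B$.

By the definition of $[\Phi]_*$, merging a small piece $y'$ into an entry $x'$ of $V$ changes $g$ by $O([\Phi]W^CBq(x')y'/A)$. Merging $y'$ into $A$ changes it by $O([\Phi]W^CBy'/A)$. Peeling again, for $A'\le\max(A,1)+B$ we get
$$|g(A,V)-g(A',\emptyset)|\lesssim[\Phi]W(X)^CB\,\frac{|A-A'|+c\sigma_2(V)}{\min(A,A')}.$$
With $V$ empty, this bounds the second differences of $A\mapsto\Phi((A))$. That function is therefore locally $C^{1,1}$, and $g(1,\emptyset)=B\,\partial\Phi+O([\Phi]W^CB^2)$. Finally, (4.3) bounds $\partial\Phi$ and gives $|D_{AB}\Phi-g(A,V)|\le[\Phi]_2WBq(B)$. ∎

**Proposition 6.3.** *Suppose $Z$ is regular and $\zeta\to1$. Then $\Lambda=N(\rho+\eta\,\mathbb E\chi(Z))$ satisfies $1\le\Lambda\lesssim1$, and*
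$$[T\Phi-\Lambda(\partial\Phi)G]_2=o(1)[\Phi].$$

*Proof.* The bounds on $\Lambda$ follow from Lemma 3.2. Take $[\Phi]=1$. Proposition 4.2 holds with an arbitrarily small power of $W$, so we may assume that $w(X)$ is bounded.

Mark two entries $x,y$ and use the notation of Section 4.2. Then $D_{xy}T\Phi$ is $N$ times the expected change in $\Phi$ on merging their clusters. This change is zero if both are joined to $z_1$. By Lemma 4.3, the event that neither is joined to $z_1$ contributes $O(q(x)q(y)/(cN))$.

Let $\mathcal E$ be the event that $x$ is joined to $z_1$ and $y$ is not. By symmetry and (6.1), it suffices to show that $\mathcal E$ contributes
$$\Lambda(\partial\Phi)(1-e^{-h_x})\,ye^{-h_y}+o\bigl(q(x)q(y)/c\bigr).\tag{6.2}$$

Let $B$ be $\rho y$ plus the masses $z_j$, $j\ge2$, that are joined to $y$. Define $A_0$ in the same way for $x$. Let $\mathcal E'$ be the event that $x,y$ are adjacent or have a common neighbour $z_j$ with $j\ge2$. On $\mathcal E\cap\mathcal E'$ the two clusters coincide. On $\mathcal E\setminus\mathcal E'$ they are distinct, with masses $A=z_1+A_0$ and $B$.

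Given $Z^+$, the triple $(A_0,B,\mathcal E')$ is independent of $\mathcal E$. Expand over edges, using $1-e^{-h_xz}\lesssim q(z)$, the same bound for $y$, and subadditivity of $q$. With all expectations conditional on $Z^+$, we obtain
$$|\mathbb EB-y(\rho+\eta\chi)|+\mathbb E\bigl[B\,(A_0+q(B)+\mathbf 1_{\mathcal E'})\bigr]\lesssim y(1+h_y)(\bar\chi^2+\chi_*).$$
Moreover $\mathbb P(\mathcal E\mid Z^+)=(1-e^{-h_xz_1})e^{-h_yz_1}$, so
$$y(1+h_y)\,\mathbb P(\mathcal E\mid Z^+)\le Mq(x)q(y)/c.$$
Replacing $z_1$ by $1$ in $y\,\mathbb P(\mathcal E\mid Z^+)$ costs at most $M|z_1-1|q(x)q(y)/c$.

Lemma 3.2 and Hölder's inequality, with $\chi_*\le\chi$, give
$$N\,\mathbb E\bigl[M(\bar\chi|z_1-1|+\bar\chi^2+\chi_*)\bigr]=o(1),\qquad N\mathbb E\chi(Z^+)=N\mathbb E\chi(Z)+o(1).$$
Put $R=|z_1-1|+A_0+q(B)+\chi$. Combining these estimates,
$$N\,\mathbb E[B;\mathcal E\setminus\mathcal E']=\Lambda(1-e^{-h_x})ye^{-h_y}+o\bigl(q(x)q(y)/c\bigr),$$
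$$N\,\mathbb E[BR;\mathcal E]=o\bigl(q(x)q(y)/c\bigr).$$
On $\mathcal E\setminus\mathcal E'$, the error in Lemma 6.2 is at most $MW(X')^CB\sqrt R$. By Lemma 4.3,
$$N\,\mathbb E[M^2W(X')^{2C}B;\mathcal E\setminus\mathcal E']\lesssim q(x)q(y)/c.$$
Cauchy–Schwarz now gives (6.2). ∎

*Proof of Proposition 4.1 in the dense regime.* Take $c=\limsup_ns_n$. By Lemma 6.1, (2.4) and (4.3), there is $\varepsilon=o(1)$ such that $|s_{n+1}/s_n-1|\le\varepsilon^2$ for all $n$, and
$$\bigl|\mu_n(\Phi)-\Phi\bigl((\sqrt{s_n/c})\bigr)\bigr|\le\varepsilon^2[\Phi]_2\qquad\text{whenever }c/2\le s_n\le2c.\tag{6.3}$$

Call $n$ *central* if $|s_n/c-1|\le2\varepsilon$. If $n$ and $n+1$ are central, Lemma 6.1 shows that all hybrids at scale $n$ are regular with $\zeta\to1$. By Propositions 4.2 and 6.3,
$$T_n\Phi=\bar\Lambda(\partial\Phi)G+\Psi,\qquad[\Psi]_2=o(1)[\Phi],\qquad[\Psi]\lesssim[\Phi]_2+[\Phi]/N,$$
where $\bar\Lambda$ is the average of $\Lambda$ over the hybrids.

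Put $\langle\Phi\rangle=[\Phi]_2+\varepsilon'[\Phi]$, where $\varepsilon'\to0$ sufficiently slowly. Then $\langle\Psi\rangle=o(1)\langle\Phi\rangle$. Set $u_n=\nu_n(G)$ and $v_n=\sup_{\langle\Phi\rangle\le1}|\nu_n(\Phi)|$. By (4.4),
$$u_{n+1}=\bar\Lambda(\partial G)u_n+o(1)v_n,\qquad v_{n+1}\lesssim|u_n|+o(1)v_n.$$
Since $\partial G\ge1-e^{-c\eta}\gtrsim1$, Lemma 2.3(ii) applies on every interval of central indices. By (6.3), $v_n\lesssim\varepsilon^2$ there. So on such an interval, either the positive or the negative increments of $\mu_n(G)$ have total size $O(\varepsilon^2)$.

Suppose infinitely many indices are not central. By the definition of $c$, there is then an interval of central indices on which $s_n/c$ rises from below $1-\varepsilon$ to above $1-\varepsilon^2$ and returns below $1-\varepsilon$. By (6.3), $\mu_n(G)$ both rises and falls by at least a constant times $\varepsilon$ on this interval. This is a contradiction. Hence all large $n$ are central, and Lemma 2.3(ii) gives $\sum v_n<\infty$. ∎

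This completes the proof of Theorem 1.1.

## 7 The tail of the volume

In this section the parameters are fixed, and constants may depend on them.

*Proof of Theorem 1.2.* Write $X_n=(|K_{n,i}|/b_n)_i$, where $b_n=L^{\alpha/2}\beta_c^{-1/2}\rho^{-n}$, and put $a_n=b_n/N^n$. Let $X_\infty$ be the limit in law of $X_n$. Since
$$\mathbb E|K_n|^p=N^{-n}b_n^{p+1}\,\mathbb E\sigma_{p+1}(X_n),$$
the moment asymptotics follow from Theorem 1.1 and (2.1).

**Step 1: Laplace transforms.** Put $\mathcal M_n(u)=a_n^{-1}\mathbb E[1-e^{-u|K|/b_n}]$ and $m_n(u)=\mathbb EF_{X_n}(u)$. The function $m_n$ is given by the same formula as $\mathcal M_n$, with $K_n$ in place of $K$.

As in [H2, Section 5.2], mark each vertex independently with probability $1-e^{-u/b_n}$. Suppose $K$ contains a mark but $K_n$ does not. Then some edge of level greater than $n$ leads from $K_n$ to a vertex that is connected to a mark off $K_n$. The expected number of such higher-level edges at a vertex is at most $\beta_c\sum_{k>n}L^{-\alpha k}$. A union bound gives
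$$0\le\mathcal M_n(u)-m_n(u)\le(1-L^{-\alpha})^{-1}m_n'(u)\,\mathcal M_n(u).\tag{7.1}$$

We have $m_n\to m_\infty$ and $m_n'\to m_\infty'$, and $m_\infty'(u)\to0$ as $u\to\infty$. Also $\mathcal M_n(u)=\eta^k\mathcal M_{n+k}(u\rho^{-k})$. Apply (7.1) at scale $n+k$, and let first $n$ and then $k$ tend to infinity. This shows that $\mathcal M_n(u)$ has a finite positive limit $\mathcal M(u)$.

The function $\Theta_n(x)=a_n^{-1}\mathbb P(|K|\ge xb_n)$ has Laplace transform $\mathcal M_n(u)/u$. By the continuity theorem and monotonicity, $\Theta_n$ converges to a non-increasing function $\Theta$ at its continuity points in $(0,\infty)$. By (1.1), $\Theta>0$.

**Step 2: $\Theta$ is continuous.** First, $\sigma_1(X_\infty)=\infty$ almost surely. Indeed, for every $k$ this positive variable has the law of $\eta^{-k}$ times the average of $N^k$ independent copies of itself, and $\eta<1$.

Fix $x>0$ and let $I_n=[(x-\varepsilon)b_n,(x+\varepsilon)b_n]$, where $\varepsilon<x/4$. We must show that $\limsup_na_n^{-1}\mathbb P(|K|\in I_n)\to0$ as $\varepsilon\to0$. By (7.1),
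$$\limsup_na_n^{-1}\,\mathbb P\bigl(|K|\in I_n,\ |K_{n+k}|<xb_n/2\bigr)\lesssim m_\infty'(\rho^{-k}),$$
with a constant depending on $x$. This is small for large $k$.

Fix such a $k$. The event $xb_n/2\le|K_{n+k}|\le2xb_n$ has probability $O(a_n)$. On this event, condition on $K_{n+k}$ and on all edges not touching it. The clusters $C$ of its complement join it independently, with probabilities $1-e^{-h_C}$. If $\Lambda'$ is another $(n+k)$-block in $\Lambda_{n+k+1}$, then
$$|C\cap\Lambda'|/b_n\lesssim h_C\lesssim|C|/b_n,$$
with constants depending on $x$ and $k$.

Let $J=\sum h_C$, summed over clusters with $|C|>2\varepsilon b_n$. If clusters with $|C|>2xb_n$ account for half of $J$, the conditional probability that $|K|\in I_n$ is at most $e^{-J/2}$. Otherwise it is $O(J^{-1/2})$ by the Kolmogorov–Rogozin inequality [R], because the other clusters have bounded $h_C$.

Finally, $J$ is at least a constant times the total mass of the entries exceeding $2\varepsilon\rho^k$ in the copy of $X_{n+k}$ associated with $\Lambda'$. This copy is independent of $K_{n+k}$. Since $\sigma_1(X_\infty)=\infty$, that mass tends to infinity in probability as $n\to\infty$ and then $\varepsilon\to0$. This proves continuity.

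Therefore $\Theta_n\to\Theta$ locally uniformly. Since $\Theta_n(x/\rho)=\eta\Theta_{n+1}(x)$ and $\eta=\rho^{1/\delta}$, the tail formula holds with $\psi(x)=a_0x^{1/\delta}\Theta(x/b_0)$.

**Step 3: $\psi$ is not constant.** Fix $\alpha/d$ and let $N\to\infty$. Then (5.4) applies, so $m_\infty(u)\to1-e^{-u}$ and $m_\infty'(u)\to e^{-u}$. For fixed $u>0$, (7.1) gives
$$1-e^{-u}-o(1)\le\mathcal M(u)\le1+o(1).$$
If $\psi$ were constant, then $\mathcal M(u)$ would be proportional to $u^{1/\delta}$, so that $\mathcal M(3^\delta)=3\mathcal M(1)$. This is impossible for large $N$. ∎

## 8 Closing remarks and open problems

**The remaining lattices.** The conjecture of [H2] remains open when $L^d<N_0$. We used large $L^d$ to make a single step of the linearized map close to an operator of rank at most two. For small $L^d$ we have no substitute for this approximation.

**Rates and universality.** For fixed $\alpha/d$ and large $L^d$, Section 5.2 shows that the relative errors in the moment formulae decay exponentially in $n$. Where we used the sign argument of Lemma 2.3(ii), we obtain no rate. We also have not shown that other kernels with the same decay lead to the same fixed point.
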